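\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\width}{width}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inn}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hm}{\mathcal H^{n-1}}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{Scalar and mean curvature comparison\\ by cutting off long necks}
\author{Claude}
\date{Autonomous unpublished manuscript}

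\begin{document}
\maketitle

\begin{abstract}
Cecchini and Zeidler used the Dirac operator to bound the length of necks, collars and bands in spin manifolds in terms of scalar and mean curvature. We show that a neck which exceeds their sharp bound can be cut off so that the rest is conformal to a metric of positive scalar curvature with mean convex boundary. This holds in every dimension $n\ge3$ and needs no spin structure. For $n\geq5$, it determines exactly which manifolds satisfy their collar estimate and which cylinders satisfy their band estimate. It proves Gromov's collar conjecture, with the constant $\pi/n$, for all orientable manifolds of these dimensions, and it shows that the band width conjecture is equivalent to Rosenberg's $S^1$-stability conjecture. We also obtain the long neck principle for distance non-increasing maps on non-spin manifolds. For area non-increasing maps we reduce it to a question about closed manifolds, which remains open.
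\end{abstract}

\tableofcontents

\section{Introduction}

A lower bound on scalar curvature limits certain distances, provided that the topology resists positive scalar curvature (psc). Gromov \cite{Gr18,Gr19} proposed several inequalities of this kind. We recall three of them, with the constants given by Cecchini and Zeidler \cite[Conjectures 1.1--1.3]{CZ}. In each of them the metric satisfies $\scal\ge n(n-1)$, where $n$ is the dimension.

\begin{conj}[Long neck]\label{conj:neck}
Let $M$ be compact, connected and oriented, and let $\Phi\colon M\to S^n$ be smooth, area non-increasing and locally constant near $\partial M$. If $\dist(\supp d\Phi,\partial M)\ge\pi/n$, then $\deg\Phi=0$.
\end{conj}

\begin{conj}[Collar width]\label{conj:collar}
Let $X$ be closed and connected, and suppose that $X\setminus\{p\}$ has no complete psc metric. Let $M$ be the complement of an open ball in $X$. Then geodesic collars of $\partial M$ have width at most $\pi/n$.
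\end{conj}

\begin{conj}[Band width]\label{conj:band}
Let $N$ be closed and connected, of dimension $n-1\ne4$, and without a psc metric. Then the two boundary components of $N\times[-1,1]$ are at distance at most $2\pi/n$.
\end{conj}

Building on \cite{Ce,Ze}, Cecchini and Zeidler refined all three bounds by bringing in the mean curvature $H$ of the boundary. Their theorems assume a spin structure and a non-vanishing index. The purpose of this article is to separate the distance estimates from any particular obstruction to psc. We show that a metric which violates one of the estimates produces a compact psc manifold with mean convex boundary, and hence a closed psc manifold. Every obstruction for closed manifolds then gives a sharp distance estimate.

For us $H$ is the sum of the principal curvatures, so the unit ball in $\R^n$ has $H=n-1$; in \cite{CZ} it is their average. For $\kappa>0$ and $|t|<\pi/(n\sqrt\kappa)$ put
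\begin{equation}\label{eq:h}
h_\kappa(t)=(n-1)\sqrt\kappa\,\tan\Big(\frac{n\sqrt\kappa\,t}{2}\Big),\qquad\text{so that}\qquad 2h_\kappa'=\kappa n(n-1)+\frac n{n-1}h_\kappa^2 .
\end{equation}
We write $h=h_1$. A \emph{domain} is a compact smooth submanifold of codimension zero, not necessarily connected.

\subsection{Length of the neck}

Our basic result is the following.

\begin{thm}[see Section~\ref{sec:spectral}]\label{thm:cut}
Let $(M,g)$ be compact and connected, with $\partial M\neq\emptyset$ and $n\ge3$. Let $K\subset\inn M$ be compact and non-empty. Suppose that for some $\kappa>0$ and $0<l<\pi/(n\sqrt\kappa)$,
\[
\scal_g\ge\kappa n(n-1)\ \text{ on }M\setminus K,\qquad H_g\ge-h_\kappa(l),\qquad \dist(K,\partial M)>l .
\]
Let $q\le\scal_g$ be a continuous function that vanishes outside $K$. Then there are a domain $D\subset\inn M$ with $K\subset\inn D$ and a metric $\hat g=w^{4/(n-2)}g$ on $D$ such that
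\[
\scal_{\hat g}>w^{-4/(n-2)}q\quad\text{on }D,\qquad H_{\hat g}>0\quad\text{on }\partial D .
\]
\end{thm}

The collar estimate \cite[Theorem 1.7]{CZ} assumes that $M$ is spin and that its double has infinite $\widehat{\mathrm A}$-area. We replace this by a condition that is necessary and sufficient.

\begin{thm}[see Section~\ref{sec:collar}]\label{thm:collar}
Let $M$ be compact and connected, with $\partial M\ne\emptyset$ and $n\ge5$. The following are equivalent.
\begin{enumerate}
\item[(a)] $M$ has no psc metric with $H\ge0$.
\item[(b)] Whenever $g$ is a psc metric on $M$ with $H_g\ge-h_\kappa(l)$, where $\kappa>0$ and $0<l<\pi/(n\sqrt\kappa)$, there is no open geodesic collar of width greater than $l$ on which $\scal_g\ge\kappa n(n-1)$.
\end{enumerate}
\end{thm}

Condition (a) holds as soon as the double of $M$ has no psc metric, so this contains \cite[Theorem 1.7]{CZ} for $n\ge5$. The bound in (b) is attained on warped torical bands \cite[Remark 1.13]{CZ}.

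The earlier results on Conjecture~\ref{conj:collar} that we know of \cite{Ce,CZ,Liu} need a spin structure and an index obstruction. We prove it under its own hypothesis, in a slightly stronger form.

\begin{thm}[see Section~\ref{sec:collar}]\label{thm:gromov}
Let $X$ be closed and connected, with $n\ge5$. Assume that $X$ is orientable or that its universal cover is spin. If $X\setminus\{p\}$ has no complete metric of uniformly positive scalar curvature, then the complement $M$ of an open ball in $X$ satisfies (a) and (b) above. In particular, Conjecture~\ref{conj:collar} holds for $X$.
\end{thm}

For spin manifolds, Conjecture~\ref{conj:neck} and its mean curvature refinement are proved in \cite[Theorem 1.4]{CZ} for even $n$ and by Shi \cite{Shi} for odd $n$. Wang, Wang, Xie and Zhu \cite{WWXZ} recently removed the spin assumption from Llarull's theorem for distance non-increasing maps. Combining their work with Theorem~\ref{thm:cut} gives the following. Here $\|d\Phi\|_{\tr}$ is the sum of the singular values of $d\Phi$.

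\begin{thm}[see Section~\ref{sec:neck}]\label{thm:neck}
Let $(M,g)$ be compact, connected and oriented, with $\partial M\neq\emptyset$, $n\ge3$ and $\scal_g\ge n(n-1)$. Let $\Phi\colon M\to S^n$ be smooth with $\|d\Phi\|_{\tr}\le n$, for example distance non-increasing. If $H_g\ge-h(l)$ and $\dist(\supp d\Phi,\partial M)\ge l$ for some $0<l<\pi/n$, then $\deg\Phi=0$.
\end{thm}

Since $h(l)\to\infty$ as $l\to\pi/n$, a neck of length $\pi/n$ suffices without any condition on $H_g$.

\subsection{Estimates of bands}

A \emph{band} is a compact manifold $V$ with a decomposition $\partial V=\partial_-V\sqcup\partial_+V$ into unions of components. Its \emph{width} is $\dist(\partial_-V,\partial_+V)$. Statement (b) below is the estimate of \cite[Theorem 7.6]{CZ}, which is proved there for spin bands of infinite vertical $\widehat{\mathrm A}$-area.

\begin{thm}[see Section~\ref{sec:band}]\label{thm:band}
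Let $N$ be closed and connected, of dimension $n-1\ge4$, and let $V=N\times[-1,1]$. The following are equivalent.
\begin{enumerate}
\item[(a)] $N\times S^1$ has no psc metric.
\item[(b)] If $\scal_g\ge n(n-1)$ and $H_g|_{\partial_\pm V}\ge\mp h(t_\pm)$ with $-\pi/n<t_-<t_+<\pi/n$, then $\width(V,g)\le t_+-t_-$.
\item[(c)] If $\scal_g\ge n(n-1)$, then $\width(V,g)<2\pi/n$.
\item[(d)] $N\times\R$ has no complete psc metric.
\end{enumerate}
\end{thm}

Thus, for each such $N$, Conjecture~\ref{conj:band}, the $S^1$-stability conjecture \cite{Ro} and the Rosenberg--Stolz conjecture \cite{RS} make the same assertion. For $n=6,7$ and orientable $N$, all three were proved with smooth $\mu$-bubbles \cite{Ra,CRZ}. The width estimates known in arbitrary dimension rest on a specific obstruction: the Rosenberg index \cite{Ce,Ze}, or a descent through singular minimal hypersurfaces \cite{BZ,Jia}.

As an illustration, a recent preprint \cite{OAI} shows that rationally essential closed oriented manifolds have no psc metric. The manifolds $N\times S^1$ and $X\#\overline X$ are rationally essential whenever $N$ and $X$ are. So that result yields, for $n\ge5$, the sharp band and collar estimates for all rationally essential $N$ and $X$, including the aspherical ones. We do not use \cite{OAI} elsewhere.

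\subsection{The method and what remains open}

We work with Gromov's $\mu$-bubbles \cite{Gr19}, but we never use their stability inequality. A minimizing region satisfies a sharp trace inequality. Inserted into the energy of the conformal Laplacian, this inequality produces exactly the coefficient $n/(n-1)$ in \eqref{eq:h}.

In dimensions $n\ge8$ the bubble may be singular. We raise the prescribed mean curvature near the singular set by a monotone iteration, and then smooth the bubble from the inside. The iteration affects only a set of small volume, because the singular sets of nested minimizers form a porous set.

The closest work known to us is that of S.~Chen \cite{Ch} on uniformly positive scalar curvature on interiors of compact manifolds. It also passes from $\mu$-bubbles to positivity of a conformal energy with boundary term. Potentials that shield one part of a manifold from the rest appear in \cite{LUY}. Smoothing minimizers through their distance functions is an idea of Gromov \cite{Gr14}, and much finer estimates for singular sets of nested minimizers appear in \cite{CMS}.

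We fall short of the three conjectures in the following ways.
\begin{itemize}
\item Theorem~\ref{thm:neck} does not cover all area non-increasing maps, and we do not claim that $\pi/n$ is optimal for the maps it does cover. Proposition~\ref{prop:closed} reduces Conjecture~\ref{conj:neck} to the area version of Listing's theorem for closed non-spin manifolds, which is open \cite[Remark 1.3]{WWXZ}.
\item Theorem~\ref{thm:gromov} omits $n\le4$, and non-orientable $X$ whose universal cover is not spin.
\item We do not prove $S^1$-stability, so we do not settle Conjecture~\ref{conj:band}.
\end{itemize}

\section{Smooth substitutes for $\mu$-bubbles}\label{sec:bubbles}

A \emph{sub-band} of a band $V$ is a domain $D$ that contains a neighborhood of $\partial_-V$ and is disjoint from $\partial_+V$. We write $\Sigma=\partial D\setminus\partial_-V$. Mean curvatures are taken with respect to outward normals. This section proves the following statement.

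\begin{prop}\label{prop:trace}
Let $(V,g)$ be a Riemannian band and let $k,f\in C^\infty(V)$ with $f\ge0$. Suppose that $H>k$ on $\partial_+V$ and $H>-k$ on $\partial_-V$. Then for every $\eps>0$ there is a sub-band $D$ such that all smooth $G\ge0$ on $D$ satisfy
\begin{equation}\label{eq:trace}
\int_\Sigma(k+f-H)\,G\le\int_D\big(|d(fG)|+kfG\big)+\int_{\partial_-V}fG+\eps\int_D\big(|dG|+G\big).
\end{equation}
\end{prop}

\subsection{Minimizers}

Let $U_\pm$ be the geodesic collar of $\partial_\pm V$ of width $3\tau$. Let $\xi$ be the unit normal field of its parallel hypersurfaces, pointing inward along $\partial_-V$ and outward along $\partial_+V$. Choose $a,\tau>0$ so small that the collars are disjoint, $a\max f\le\eps/2$, and
\[
\dv\xi\ge k+2a\ \text{ on }U_+,\qquad \dv\xi\le k-2a\ \text{ on }U_- .
\]
Put $\Lambda=\max|k|+\max f+a+1$. We call $p\in C^\infty(V)$ \emph{admissible} if $k+a\le p\le\Lambda$ everywhere and $p=k+a$ within distance $\tau$ of $\partial V$. For a set $E\subset V$ of finite perimeter let
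\[
J_p(E)=P(E;\inn V)+\int_{\partial_+V}1_E+\int_{\partial_-V}(1-1_E)-\int_Ep,
\]
where boundary values are understood as traces. A \emph{minimizer} is a set that minimizes $J_p$ for some admissible $p$. Minimizers exist for every $p$.

If $U\subset U_+$ is a geodesic collar of $\partial_+V$, the divergence theorem gives
\[
J_p(E\setminus U)\le J_p(E)-\int_{E\cap U}(\dv\xi-p).
\]
A symmetric inequality holds for $E\cup U_-$. Hence a minimizer contains $U_-$, avoids the $\tau$-collar of $\partial_+V$, and satisfies
\begin{equation}\label{eq:barrier}
a\vol(E\cap U_+)\le\int_V(p-k-a).
\end{equation}

Since $|p|\le\Lambda$, minimizers are almost minimizers of perimeter in $\inn V$, with uniform constants. We take the closed representative of $E$ and write $\Gamma=\partial E\setminus\partial_-V$. We use the following standard facts \cite{Gi,Ma,Mo}. The positive constants $r_0,c,C$ in this section do not depend on $p$ or $E$.
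\begin{enumerate}
\item[(R1)] For $x\in\Gamma$ and $r\le r_0$ we have $cr^{n-1}\le\Hm(\Gamma\cap B_r(x))\le Cr^{n-1}$ and $\vol(E\cap B_r(x))\ge cr^n$.
\item[(R2)] Outside a compact set $S(E)$ of dimension at most $n-8$, the set $\Gamma$ is a smooth hypersurface with $H=p$.
\item[(R3)] Rescalings of minimizers about boundary points, by factors tending to infinity, subconverge to a perimeter minimizer in $\R^n$. The boundaries converge locally in Hausdorff distance, and limits of singular points are singular.
\item[(R4)] A boundary point is regular if a tangent cone there contains a half-space or is contained in one.
\end{enumerate}

\begin{lem}\label{lem:layer}
If $E$ minimizes $J_p$ and $F\ge0$ is Lipschitz on $V$, then
\[
\int_\Gamma F\le\int_E\big(|dF|+pF\big)+\int_{\partial_-V}F .
\]
\end{lem}
\begin{proof}
For almost every $s>0$, comparing $E$ with $E\cap\{F\le s\}$ gives
\[
\Hm(\Gamma\cap\{F>s\})\le\Hm(E\cap\{F=s\})+\Hm(\partial_-V\cap\{F>s\})+\int_{E\cap\{F>s\}}p .
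\]
Integrate over $s$ and use the coarea formula.
\end{proof}

If $\Gamma$ is smooth and $p=k+a$, this already proves Proposition~\ref{prop:trace}: take $D=E$ and $F=fG$. The rest of the section deals with singularities.

\subsection{Raising the mean curvature near the singular set}

We write $N_\rho(A)$ for the open $\rho$-neighborhood of a set $A$.

\begin{lem}\label{lem:porous}
There is a function $\omega$ with $\omega(\rho)\to0$ as $\rho\to0$ and with the following property. If $\mathcal F$ is a family of minimizers that is totally ordered by inclusion, and $Z=\bigcup_{E\in\mathcal F}S(E)$, then $\vol N_\rho(Z)\le\omega(\rho)$.
\end{lem}
\begin{proof}
We claim that there is $\eta>0$, independent of $\mathcal F$, such that every ball $B_r(x)$ with $x\in Z$ and $r\le\eta$ contains a ball of radius $\eta r$ that misses $Z$.

Otherwise there are families $\mathcal F_j$, members $E_j\in\mathcal F_j$, points $x_j\in S(E_j)$ and radii $r_j\to0$ such that $Z_j$ meets every ball of radius $r_j/j$ in $B_{r_j}(x_j)$. Rescale by $1/r_j$ about $x_j$. A subsequence of the $E_j$ converges to a perimeter minimizer $E_\infty\subset\R^n$ with $0\in\partial E_\infty$. Choose a regular point $y\in\partial E_\infty$ with $|y|<1/2$. There are $E_j'\in\mathcal F_j$ and points of $S(E_j')$ that converge to $y$. By (R3), a subsequence of the $E_j'$ converges to a minimizer $E_\infty'$ that is singular at $y$. But $E_\infty'$ contains $E_\infty$ or is contained in it, so it is regular at $y$ by (R4). This proves the claim.

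If the lemma fails, there are families $\mathcal F_j$ and $\rho_j\to0$ with $\vol N_{\rho_j}(Z_j)$ bounded away from zero. Let $Z_\infty$ be a Hausdorff limit of the closures of the $Z_j$. By the claim, for $x\in Z_\infty$ and $r\le\eta$, the ball $B_{2r}(x)$ contains a ball of radius $\eta r/2$ that misses $Z_\infty$. So the compact set $Z_\infty$ has no density points and has measure zero. Every neighborhood of it contains $N_{\rho_j}(Z_j)$ for large $j$, a contradiction.
\end{proof}

\begin{lem}\label{lem:iterate}
For every $\delta>0$ there are an admissible $p$ and a minimizer $E$ of $J_p$ such that $p=\Lambda$ near $S(E)$ and $\vol\{p\ne k+a\}\le\delta$.
\end{lem}
\begin{proof}
Let $V'=\{x:\dist(x,\partial V)\ge2\tau\}$ and $\rho<\tau/2$. Cover $V'$ by finitely many open balls $B_j$ of radius $\rho$ with centers in $V'$. Let $\beta_j\colon V\to[0,1]$ be smooth, equal to $1$ on $B_j$, and supported in the concentric ball of radius $2\rho$. For a set $I$ of indices put
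\[
p_I=\Lambda-(\Lambda-k-a)\prod_{j\in I}(1-\beta_j).
\]
These functions are admissible and increase with $I$. Moreover $p_I=\Lambda$ on $\bigcup_{j\in I}B_j$.

Suppose that $E$ minimizes $J_p$ and $E'$ minimizes $J_{p'}$, where $p\le p'$. Submodularity of the perimeter gives
\[
J_{p'}(E\cup E')+J_p(E\cap E')\le J_{p'}(E')+J_p(E).
\]
Hence $E\cup E'$ also minimizes $J_{p'}$.

Start with $I_0=\emptyset$ and a minimizer $E_0$ for $p_{I_0}$. Suppose that some point of $S(E_i)\cap V'$ is not covered by the balls with index in $I_i$. Add the index of a ball containing that point to obtain $I_{i+1}$, and choose a minimizer $E_{i+1}\supset E_i$ for $p_{I_{i+1}}$. There are finitely many indices, so the process stops. Let $p$ and $E$ be the final function and set.

Then $p=\Lambda$ near $S(E)\cap V'$. The set $\{p\ne k+a\}$ lies in $N_{3\rho}(\bigcup_iS(E_i))$, and the $E_i$ are nested. By Lemma~\ref{lem:porous} its volume is at most $\omega(3\rho)$. For small $\rho$ this is less than $\delta$. For small $\rho$, \eqref{eq:barrier} and (R1) also force $\Gamma\subset V'$, so that $S(E)\subset V'$.
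\end{proof}

\subsection{Cutting off and smoothing}

Let $E$ be a minimizer of $J_p$ and $S=S(E)$.

\begin{lem}\label{lem:cutoff}
Let $U$ be a neighborhood of $S$ and $\delta>0$. There is a Lipschitz function $\chi\colon V\to[0,1]$ that vanishes near $S$, equals $1$ outside $U$, and satisfies $\int_{B_r(x)}|d\chi|\le\delta r^{n-1}$ for all $x$ and all $r\le r_0$.
\end{lem}
\begin{proof}
For small $t$ let $\chi_t=\min\{1,\max\{0,\dist(\cdot,S)/t-1\}\}$. If $r<t$, then $\int_{B_r(x)}|d\chi_t|\le Cr^n/t$. If $r\ge t$, cover $N_{2t}(S)\cap B_r(x)$ by balls of radius $4t$ centered on a maximal $2t$-separated subset of $S\cap B_{3r}(x)$. Then (R1) gives
\[
\int_{B_r(x)}|d\chi_t|\le C\,\Hm\big(\Gamma\cap N_t(S)\cap B_{4r}(x)\big)\le\min\{Cr^{n-1},m(t)\},
\]
where $m(t)=C\,\Hm(\Gamma\cap N_t(S))$. By (R2), $m(t)\to0$ as $t\to0$.

Choose $t_1$ with $N_{2t_1}(S)\subset U$. Then choose $t_{i+1}\le t_i/2$ with $m(t_{i+1})\le2^{-i}t_i^{n-1}$. Fix $r$ and consider $\sum_i\int_{B_r(x)}|d\chi_{t_i}|$. The indices with $t_i>r$ contribute at most $2Cr^{n-1}$. The first index with $t_i\le r$ contributes at most $Cr^{n-1}$, and the later ones at most $r^{n-1}$ in total. So the average of $\chi_{t_1},\dots,\chi_{t_N}$ has the required properties when $N$ is large.
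\end{proof}

\begin{lem}\label{lem:smooth}
Suppose that $p=\Lambda$ on an open neighborhood $U'\Subset\inn V$ of $S$. Then there is a sub-band $D\subset E$ that agrees with $E$ outside a compact subset of $U'$ and has $H\ge\Lambda-1$ on $\Sigma\cap U'$. It can be chosen to contain the $2\tau$-collar of $\partial_-V$.
\end{lem}
\begin{proof}
Fix open sets $S\subset U_1\Subset U_2\Subset U_3\Subset U'$. Fix a smooth $\zeta\colon V\to[0,1]$ with compact support in $U'$ and $\zeta=1$ on $U_3$. Let $\varrho=\dist(\cdot,\Gamma)$ on $E$, and let $T=\{t\le\varrho\le3t\}$ for a small $t>0$. Then $\varrho$ is smooth near $T\setminus U_1$. Put $u=e^{-A\varrho}$, where $A$ will be large depending on $t$. We consider the following condition on a smooth function $v$:
\begin{equation}\label{eq:convex}
\tr_{e^\perp}\Hess v>(\Lambda-1)|dv|\qquad\text{for all unit vectors }e.
\end{equation}
It implies that regular sublevel sets of $v$ have $H>\Lambda-1$.

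\emph{Step 1: each $x\in T\cap\overline{U_3}$ has a neighborhood with a smooth function $u_x\le u$ that satisfies \eqref{eq:convex} and $u_x(x)=u(x)$.}
Let $y\in\Gamma\cap U'$ be a nearest point to $x$. A ball in $E$ touches $\Gamma$ at $y$, so $y$ is regular by (R4). Let $\Gamma'$ be a small piece of hypersurface that is tangent to $\Gamma$ at $y$ and otherwise lies outside $E$. Choose it so that its principal curvatures at $y$ are those of $\Gamma$ minus $1/(4n)$.

Then $y$ is the only nearest point of $\Gamma'$ to $x$, and $x$ is not a focal point of $\Gamma'$. So $\varrho'=\dist(\cdot,\Gamma')$ is smooth near $x$. Moreover $\varrho'\ge\varrho$, with equality at $x$.

Let $B=-\Hess_x\varrho'$, which annihilates $\nabla\varrho'$. The Riccati equation gives $\tr B\ge\Lambda-\frac14-Ct\ge\Lambda-\frac12$. Comparison with $\dist(\cdot,y)$ gives $B\ge-(C/t)g$. Put $u_x=e^{-A\varrho'}$, and write $e=\cos\alpha\,\nabla\varrho'+\sin\alpha\,e'$ with $e'$ a unit vector orthogonal to $\nabla\varrho'$. At $x$,
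\[
\frac{\tr_{e^\perp}\Hess u_x}{|du_x|}=\cos^2\alpha\,\tr B+\sin^2\alpha\,\big(A+\tr B-B(e',e')\big)\ge\Lambda-\frac12,
\]
provided that $A\ge\Lambda+nC/t$. This proves Step 1. The same computation shows that $u$ itself satisfies \eqref{eq:convex} on $T\cap(\overline{U_3}\setminus U_1)$.

\emph{Step 2: patching.}
Let $\beta\colon V\to[-1,1]$ be smooth, with $\beta=-1$ near $\overline{U_1}$ and $\beta=1$ outside $U_2$. For small $s>0$, the function $u_0=u+s\beta$ still satisfies \eqref{eq:convex} on $T\cap(\overline{U_3}\setminus U_1)$. We use $u_0$ on $T\setminus U_1$.

For $x\in T\cap\overline{U_2}$, on a small closed ball of radius $r_x$ about $x$, put
\[
v_x=u_x+\sigma_x\big(\tfrac12r_x^2-\dist(\cdot,x)^2\big).
\]
Choose $\sigma_x>0$ so small that $v_x$ satisfies \eqref{eq:convex} and $v_x<u+s/2$. Then $v_x>u$ at $x$, and $v_x<u$ on the boundary of the ball. Finitely many of the sets $\{v_x>u\}$ cover $T\cap\overline{U_2}$.

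The maximum of these finitely many $v_x$ and of $u_0$ exceeds $u$ on all of $T$. On the other hand, each of these functions is less than $u$ at the edge of its domain. Hence their regularized maximum $v$ \cite[Lemma I.5.18]{De}, taken with a small parameter, is smooth on $T$. It satisfies $u<v<u+2s$, and $v=u+s$ outside $U_2$.

A regularized maximum is a convex function of its arguments whose partial derivatives are non-negative and sum to $1$. Since $\Lambda-1\ge0$, it preserves \eqref{eq:convex}. So $v$ satisfies \eqref{eq:convex} on $T\cap U_3$.

\emph{Step 3: the domain.}
Let $b$ be a regular value of $v$ close to $e^{-2At}+s$. For small $s$, the level set $\{v=b\}$ lies in $\{t<\varrho<3t\}$. So $D_1=\{x\in T:v(x)\le b\}\cup\{\varrho\ge3t\}$ is a smooth domain, with $H>\Lambda-1$ in $U_3$. Outside $U_2$ it equals $\{\varrho\ge t'\}$ for some $t'<3t$.

Define $D$ to be $D_1$ in $U_3$ and $\{x\in E:\varrho\ge t'\zeta\}$ outside $U_2$. The two descriptions agree on the overlap. Outside $U_2$, the boundary of $D$ converges smoothly to that of $E$ as $t\to0$. So $D$ has the required properties for small $t$.
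\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
Let $0<\delta<1$. Take $p$ and $E$ from Lemma~\ref{lem:iterate}. Let $U\Subset\inn V$ be an open neighborhood of $S$ on which $p=\Lambda$, and note that $U\subset W:=\{p\ne k+a\}$. Take $\chi$ from Lemma~\ref{lem:cutoff}. Take $D$ from Lemma~\ref{lem:smooth}, for a neighborhood $U'\subset U$ of $S$ on which $\chi=0$.

On $\Sigma\setminus U$ we have $H=p\ge k+a$ and $\chi=1$. On $\Sigma\cap U$ we have $H\ge\Lambda-1\ge k+f+a$. In both cases $k+f-H\le\chi f-a$. The sets $D$ and $E$ agree outside $U'$, so Lemma~\ref{lem:layer} applies to $F=\chi fG$. Using $\chi p\le k+a+2\Lambda1_W$, we obtain
\begin{equation}\label{eq:almost}
\int_\Sigma(k+f-H)G+a\int_\Sigma G\le\int_D\big(|d(fG)|+kfG+afG\big)+\int_{\partial_-V}fG+\int_DG\,d\mu,
\end{equation}
where $d\mu=f\,(|d\chi|+2\Lambda1_W)\,d\vol$.

Since $\vol W\le\delta$, we have $\mu(B_r(x))\le C\delta^{1/n}r^{n-1}$ for all $r\le r_0$. The Meyers--Ziemer inequality \cite{MZ} states that a bound $\mu(B_r)\le\theta r^{n-1}$ implies $\int|\psi|\,d\mu\le C\theta\|\psi\|_{BV}$. We apply it to $\psi=G1_D$ in a closed manifold containing $V$. The trace of $G$ on $\partial_-V$ is controlled in the fixed $2\tau$-collar, which lies in $D$. Therefore
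\[
\int_DG\,d\mu\le C\delta^{1/n}\Big(\int_D(|dG|+G)+\int_\Sigma G\Big),
\]
with $C$ independent of $\delta$. Choose $\delta$ with $C\delta^{1/n}\le\min\{a,\eps/2\}$. Since $af\le\eps/2$, \eqref{eq:almost} gives \eqref{eq:trace}.
\end{proof}

\section{Spectral estimates}\label{sec:spectral}

Let $n\ge3$ and $c_n=4(n-1)/(n-2)$. The \emph{conformal energy} of a compact Riemannian manifold $D$ is
\[
\En_D(\varphi)=\int_D\big(c_n|d\varphi|^2+\scal\,\varphi^2\big)+2\int_{\partial D}H\varphi^2 .
\]
For $\hat g=w^{4/(n-2)}g$ and the outward unit normal $\nu$, we have
\begin{equation}\label{eq:conf}
\scal_{\hat g}=w^{-\frac{n+2}{n-2}}\big(-c_n\Delta w+\scal_gw\big),\qquad
H_{\hat g}=w^{-\frac n{n-2}}\big(\tfrac{c_n}2\partial_\nu w+H_gw\big).
\end{equation}
Positive definiteness of $\En_D$ depends only on the conformal class. We recall a standard consequence of \eqref{eq:conf}.

\begin{lem}\label{lem:conf}
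Let $q$ and $T$ be continuous functions on $D$ and $\partial D$, respectively. Suppose that $\En_D(\varphi)>\int_Dq\varphi^2+2\int_{\partial D}T\varphi^2$ for all $0\ne\varphi\in H^1(D)$. Then some metric $\hat g=w^{4/(n-2)}g$ satisfies $\scal_{\hat g}>w^{-4/(n-2)}q$ and $H_{\hat g}>w^{-2/(n-2)}T$.
\end{lem}
\begin{proof}
By compactness, the difference of the two sides is coercive on $H^1(D)$. So the hypothesis persists for nearby smooth functions $q'>q$ and $T'>T$. On each component, let $w>0$ be the first eigenfunction of $-c_n\Delta+\scal-q'$ with the boundary condition $\frac{c_n}2\partial_\nu w+(H-T')w=0$. Its eigenvalue is positive, and \eqref{eq:conf} gives the claim.
\end{proof}

The next estimate takes the place of the estimate for Callias operators in \cite[Section 4]{CZ}.

\begin{prop}\label{prop:spectral}
Let $(V,g)$ be a Riemannian band with $n\ge3$. Let $f\ge0$ be smooth, with
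\begin{equation}\label{eq:potential}
\scal+\frac n{n-1}f^2-2|df|>0\ \text{ on }V,\qquad H+f>0\ \text{ on }\partial_+V .
\end{equation}
Suppose that either $f=0$ on $\partial_-V$ or $H>f$ on $\partial_-V$. Then there are a sub-band $D$ and $b>0$ such that, for all $\varphi\in H^1(D)$,
\begin{equation}\label{eq:spectral}
\int_D\big(c_n|d\varphi|^2+\scal\,\varphi^2\big)+2\int_\Sigma H\varphi^2+2\int_{\partial_-V}f\varphi^2\ge b\int_D\varphi^2 .
\end{equation}
\end{prop}
\begin{proof}
Let $3b>0$ be a lower bound for the first expression in \eqref{eq:potential}. Put $k=-f+\beta$, where $\beta\ge0$ is smooth and chosen as follows. If $H>f$ on $\partial_-V$, take $\beta=0$. If $f=0$ on $\partial_-V$, take $\beta>-H$ on $\partial_-V$, supported in a collar so thin that $2\beta f\le b$.

Then Proposition~\ref{prop:trace} applies. It suffices to treat smooth $\varphi$, and we take $G=\varphi^2$. Since $k+f\ge0$, we get
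\begin{align*}
-2\int_\Sigma H\varphi^2\le{}&\int_D\Big(4f|\varphi||d\varphi|+\big(2|df|-2f^2+b\big)\varphi^2\Big)\\
&+2\int_{\partial_-V}f\varphi^2+2\eps\int_D\big(|d\varphi|^2+2\varphi^2\big).
\end{align*}
Now use
\[
4f|\varphi||d\varphi|\le(c_n-2\eps)|d\varphi|^2+\frac{4f^2}{c_n-2\eps}\varphi^2
\qquad\text{and}\qquad 2-\frac4{c_n}=\frac n{n-1}.
\]
For small $\eps$ this gives \eqref{eq:spectral}.
\end{proof}

Theorem~\ref{thm:cut} is the case $\partial_0M=\emptyset$ of the following statement.

\begin{thm}\label{thm:cut2}
Let $(M,g)$ be compact and connected, with $n\ge3$, $\partial M=\partial_0M\sqcup\partial_1M$ and $\partial_1M\ne\emptyset$. Let $K\supset\partial_0M$ be compact and non-empty, and let $0<l<\pi/(n\sqrt\kappa)$. Suppose that
\begin{itemize}
\item $\scal_g\ge\kappa n(n-1)$ on $M\setminus K$ and $\dist(K,\partial_1M)>l$;
\item $H_g\ge0$ on $\partial_0M$ and $H_g\ge-h_\kappa(l)$ on $\partial_1M$.
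\end{itemize}
Let $q\le\scal_g$ be continuous and zero outside $K$. Then $K$ has a neighborhood $D\subset M\setminus\partial_1M$ which is a domain and carries a metric $\hat g=w^{4/(n-2)}g$ with $\scal_{\hat g}>w^{-4/(n-2)}q$ and $H_{\hat g}>0$.
\end{thm}
\begin{proof}
Choose $l'>l$ smaller than both $\dist(K,\partial_1M)$ and $\pi/(n\sqrt\kappa)$. Smoothing a distance function gives $x\colon M\to[0,l']$ with $|dx|<1$, with $x=l'$ on $\partial_1M$, and with $x=0$ on a domain $K'$ that is a neighborhood of $K$.

Let $V$ be the closure of $M\setminus K'$, with $\partial_+V=\partial_1M$. By \eqref{eq:h}, the function $f=h_\kappa\circ x$ satisfies \eqref{eq:potential} on $V$, and it vanishes on $\partial_-V$. Let $D_V$ be the sub-band given by Proposition~\ref{prop:spectral}, and put $D=K'\cup D_V$. Then
\[
\En_D(\varphi)-\int_Dq\varphi^2\ge c_n\int_{K'}|d\varphi|^2+b\int_{D_V}\varphi^2 .
\]
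Every component of $K'$ meets $D_V$, so the right-hand side vanishes only for $\varphi=0$. Apply Lemma~\ref{lem:conf}.
\end{proof}

\section{Estimates of collars}\label{sec:collar}

We need three known results. A metric on a manifold with boundary is \emph{doubling} if it extends smoothly to the double by reflection.
\begin{enumerate}
\item[(S1)] A psc metric with $H\ge0$ along a compact boundary component can be deformed, in an arbitrarily small neighborhood of that component, to a psc metric that is doubling there \cite{BH}.
\item[(S2)] Surgery of codimension at least $3$ preserves psc, and changes the metric only near the surgery sphere \cite{GL}. The same holds for equivariant surgery and invariant metrics; see \cite{BB} and \cite[Theorem 2]{Ha}.
\item[(S3)] Let $W$ be a compact cobordism between closed $n$-manifolds $Y_0$ and $Y_1$, with $n\ge5$. Suppose that $TW$ is stably the pull-back of a stable bundle along a map $r\colon W\to B$, and that $r|_{Y_1}$ is $2$-connected. Then $Y_1$ is obtained from $Y_0$ by surgeries of codimension at least $3$ \cite{GL,EF}.
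\end{enumerate}

\begin{lem}\label{lem:handles}
Let $M$ be compact with $n\ge5$, and let $C$ be a closed collar of $\partial M$. Let $D\subset\inn M$ be a domain whose interior contains the closure of $M\setminus C$. If $D$ has a psc metric with $H\ge0$, then so does $M$.
\end{lem}
\begin{proof}
View $C\cap D$ as a cobordism from $\partial D$ to the inner boundary of $C$. Choose a handle decomposition of it on $\partial D$, with the handles ordered by index. Let $R$ be the union of $M\setminus\inn D$ and the handles of index at most $2$. Let $D'$ be the closure of $M\setminus R$. Thus $D'$ arises from $D$ by successively removing tubular neighborhoods of properly embedded discs of dimension $j\le2$.

The collar $C$ is obtained from $R$ by attaching handles of index at least $3$. Hence $R\to C$ induces isomorphisms on $\pi_0$ and $\pi_1$, and $(R,\partial M)$ is $1$-connected. Since $n\ge5$, the cobordism $R$ has a handle decomposition on $\partial M$ without handles of index $0$ or $1$ \cite{Wa}. Dually, $M$ is obtained from $D'$ by attaching handles of index $j\le n-2$.

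Now pass to doubles, with $\Z/2$ acting by reflection. Removing a $j$-disc becomes an equivariant surgery on the doubled disc, which is a $j$-sphere of codimension $n-j\ge3$. Attaching a $j$-handle becomes an equivariant surgery on a $(j-1)$-sphere in the fixed set, of codimension $n-j+1\ge3$. By (S1) and (S2), the double of $M$ has an invariant psc metric. Its fixed set $\partial M$ is totally geodesic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collar}]
Suppose that (b) fails. Let $C$ be a closed geodesic collar, of width slightly greater than $l$, on which $\scal_g\ge\kappa n(n-1)$. Apply Theorem~\ref{thm:cut} with $K$ the closure of $M\setminus C$ and $q=0$. Then Lemma~\ref{lem:handles} shows that (a) fails.

Conversely, a psc metric with $H\ge0$ violates (b) when $\kappa$ and $l$ are small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gromov}]
It suffices to prove (a). Then (b) follows from Theorem~\ref{thm:collar}. Conjecture~\ref{conj:collar} follows from (b), because $H_g\ge-h(l)$ when $l$ is close to $\pi/n$.

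So suppose that (a) fails. By (S1), $M$ has a doubling psc metric $g$. We construct a complete metric of uniformly positive scalar curvature on $X\setminus\{p\}$.

\medskip
\emph{Case 1: $X$ is oriented and its universal cover is not spin.}
Let $\pi=\pi_1X$. Kill $\pi$ by surgeries on circles in $\inn M$. By (S2), this gives a simply connected psc manifold $M_0$ whose metric equals $g$ near the boundary. Let $X_0$ be $M_0$ with the ball glued back in.

Some embedded $2$-sphere in $M$ has non-trivial normal bundle, and it can be moved off the circles. So $X_0$ is not spin, and it has a psc metric by \cite[Corollary C]{GL}. The manifold $M\cup\overline{M_0}=X\#\overline{X_0}$ has a psc metric too, because $g$ is doubling. Mapping $X_0$ to the base point of $B\pi$, we have
\[
[X]=[X\#\overline{X_0}]+[X_0]\qquad\text{in }\Omega_n^{SO}(B\pi).
\]
The map $X\to BSO\times B\pi$ is $2$-connected. By (S3) and (S2), $X$ has a psc metric. The construction of \cite{GL} then gives a psc metric with a cylindrical end on $X\setminus\{p\}$.

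\medskip
\emph{Case 2: the universal cover of $X$ is spin.}
We first construct a cylinder that can be attached to $M$ repeatedly.

Every boundary component of the universal cover $\widetilde M$ has a collar isometric to that of $\partial M\cong S^{n-1}$. Fix one component $\Sigma_0$. Attach a mirror copy of $\widetilde M$ along each of the other components, and repeat this at every new boundary component. The result is a complete connected manifold $Z$ of uniformly positive scalar curvature, with totally geodesic boundary $\Sigma_0$. It is spin, since it consists of spin pieces glued along simply connected hypersurfaces.

If $Z$ is compact, put $D=Z$. Otherwise, apply Theorem~\ref{thm:cut2} to a sufficiently large connected domain in $Z$, with $K=\partial_0M=\Sigma_0$ and $q=0$. In both cases we obtain a compact spin neighborhood $D$ of $\Sigma_0$, with a conformal psc metric that has $H\ge0$. Use (S1) to double $D$ along $\partial D\setminus\Sigma_0$. This gives a psc manifold $P$ with boundary $\Sigma_0\sqcup\Sigma_0$ and $H\ge0$. Near each boundary sphere its metric is conformal to $g$.

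Capping off $P$ with two balls gives the double of a compact spin manifold, and this is a spin boundary. By (S3) with $B=B\mathrm{Spin}$, surgeries of codimension at least $3$ turn it into $S^n$. The surgery spheres can be moved off the two balls. By (S2) we therefore get a psc metric on $P'=S^{n-1}\times[0,1]$ that agrees with the metric of $P$ near the boundary. In particular, $\En_{P'}$ is positive definite.

Change this metric conformally so that it equals $g$ near both boundary spheres. Then $\En_{P'}$ is still positive definite and $H=0$. So the operator $L=-c_n\Delta+\scal$ has a positive first Neumann eigenvalue $\lambda$ on $P'$. Let $w_0>0$ be a corresponding eigenfunction.

Now let
\[
Y=M\cup P'\cup\overline{P'}\cup P'\cup\cdots,
\]
where consecutive copies of $P'$ are glued by reflection. Then $Y$ is diffeomorphic to $X\setminus\{p\}$. Its metric is smooth and complete, and has bounded geometry. Summing the Neumann inequalities over the pieces shows that $L$ has a positive lower bound on $L^2(Y)$.

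Extend $w_0$ along the chain by reflection, and then over $M$ as a smooth positive function. Outside a compact set, $Lw_0=\lambda w_0$. Choose a smooth $\psi\ge0$ with compact support such that $Lw_0+\psi$ has a positive lower bound. The function $v=L^{-1}\psi\in L^2(Y)$ is non-negative, and it is bounded by local elliptic estimates.

Hence $w=w_0+v$ lies between two positive constants, and $Lw$ has a positive lower bound. By \eqref{eq:conf}, multiplying the metric of $Y$ by $w^{4/(n-2)}$ gives a complete metric of uniformly positive scalar curvature.
\end{proof}

\section{Estimates of bands}\label{sec:band}

We say that a domain $D$ in a band $V$ \emph{separates} if every path from $\partial_-V$ to $\partial_+V$ meets $\inn D$. The first step applies to bands of arbitrary topology.

\begin{prop}\label{prop:band}
Let $(V,g)$ be a connected band with $\partial_\pm V\ne\emptyset$, $n\ge3$ and $\scal_g\ge n(n-1)$. Let $-\pi/n<t_-<t_+<\pi/n$. Suppose that $H_g|_{\partial_\pm V}\ge\mp h(t_\pm)$ and $\width(V,g)>t_+-t_-$. Then $V$ contains a separating domain that has a conformal psc metric with $H>0$.
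\end{prop}
\begin{proof}
Enlarging $[t_-,t_+]$ slightly, we may assume that $t_\pm\ne0$ and that the boundary inequalities are strict. Choose a smooth $x\colon V\to[t_-,t_+]$ with $|dx|<1$ and $x=t_\pm$ on $\partial_\pm V$, and with $0$ as a regular value.

Suppose that $t_-<0<t_+$. Apply Proposition~\ref{prop:spectral} with $f=|h\circ x|$ to each of the bands $\{x\ge0\}$ and $\{x\le0\}$. In both, the role of $\partial_-V$ is played by $\{x=0\}$, where $f=0$. The union $D$ of the two sub-bands separates. Adding the two inequalities \eqref{eq:spectral} shows that $\En_D$ is positive definite.

Suppose that $0<t_-$. Apply Proposition~\ref{prop:spectral} to $V$ with $f=h\circ x$. Since $H>f$ on $\partial_-V$, the resulting sub-band again has positive definite energy. The case $t_+<0$ is symmetric.

In each case Lemma~\ref{lem:conf} completes the proof.
\end{proof}

\begin{lem}\label{lem:circle}
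Let $N$ be closed and connected, of dimension $n-1\ge4$. Suppose that $N\times[-1,1]$ contains a separating domain $D$ that has a psc metric with $H\ge0$. Then $N\times S^1$ has a psc metric.
\end{lem}
\begin{proof}
After enlarging and rescaling the interval, we may assume that $D\subset N\times(-1,1)$. Write $D=\{u\ge0\}$, where $u\in C^\infty(N\times\R)$ has $0$ as a regular value. The domain
\[
B_0=\{(y,t,s)\in N\times\R^2:s^2\le u(y,t)\}
\]
is bounded by the double of $D$, which has a psc metric by (S1). Let $B^2\subset\R^2$ be a large disc about the origin. Then $W=(N\times B^2)\setminus\inn B_0$ is a cobordism from this double to $N\times S^1$.

Since $D$ separates, there is $v\in C^\infty(N\times\R)$ with $v^{-1}(0)\subset\inn D$ and $v(y,t)=t$ for $|t|\ge1$. The map $(v,s)$ has no zero on $W$. So we can define
\[
r\colon W\to N\times S^1,\qquad r(y,t,s)=\Big(y,\frac{(v,s)}{|(v,s)|}\Big).
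\]
On $N\times\partial B^2$ this map is homotopic to the identity, by linear interpolation between $v$ and $t$. Moreover $TW\cong r^*(TN\oplus\R^2)$. Now apply (S3) and (S2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:band}]
Proposition~\ref{prop:band} and Lemma~\ref{lem:circle} show that (a) implies (b). Taking $t_\pm$ close to $\pm\pi/n$ shows that (b) implies (c). If (a) fails, then the infinite cyclic cover of $N\times S^1$ shows that (c) and (d) both fail.

It remains to show that (a) implies (d). Let $g$ be a complete psc metric on $N\times\R$. Choose a smooth function $x$ with $|dx|<1$ that tends to $\pm\infty$ at the two ends and has $0$ as a regular value. Let $\sigma>0$ be a lower bound for $\scal_g$ on $\{|x|\le1\}$.

Take $L$ large, with $\pm L$ regular values of $x$. Then there is a smooth $F\colon[0,L)\to[0,\infty)$ with $F(0)=0$, with $0\le F'\le\sigma/2$ on $[0,1]$, and with $F(t)=2/(L-t)$ for $t\ge1$. For $t\ge1$ we have $2F'=F^2$. So $f=F(|x|)$ satisfies the first inequality in \eqref{eq:potential} on both halves of $\{|x|<L\}$.

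The level sets $\{x=\pm L'\}$ have bounded mean curvature as $L'\nearrow L$. So the second inequality in \eqref{eq:potential} holds on them when $L'$ is close to $L$. As in the proof of Proposition~\ref{prop:band}, we obtain a separating psc domain with $H>0$. By Lemma~\ref{lem:circle}, (a) fails.
\end{proof}

\section{A long neck principle without spin}\label{sec:neck}

For a linear map $A$ between $n$-dimensional Euclidean spaces, let $\mathfrak a(A)$ denote one of the two quantities
\[
\frac{n-1}n\|A\|_{\tr}^2\qquad\text{or}\qquad n(n-1)\|\Lambda^2A\|.
\]
Both are continuous and homogeneous of degree two, and both are at most $n(n-1)\|A\|^2$. The condition $\mathfrak a(d\Phi)\le n(n-1)$ means $\|d\Phi\|_{\tr}\le n$ in the first case. In the second it means that $\Phi$ is area non-increasing.

\begin{prop}\label{prop:closed}
Let $(M,g)$ be compact, connected and oriented, with $\partial M\neq\emptyset$ and $n\ge3$. Let $\Phi\colon M\to S^n$ be smooth and of non-zero degree. Suppose that for some $0<l<\pi/n$,
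\[
\scal_g\ge n(n-1)\ge\mathfrak a(d\Phi),\qquad H_g\ge-h(l),\qquad\dist(\supp d\Phi,\partial M)\ge l .
\]
Then there are a closed connected oriented Riemannian $n$-manifold $Y$ and a smooth map $\Psi\colon Y\to S^n$ of non-zero degree with $\scal_Y>\mathfrak a(d\Psi)$.
\end{prop}
\begin{proof}
\emph{Step 1: lengthening the neck.}
The compact set $A_l=\{\dist(\cdot,\partial M)\le l\}$ has finitely many components, and $d\Phi=0$ on it. Consider a component, on which $\Phi$ has the constant value $z$. On its $3\eta$-neighborhood, $\|d\Phi\|=o(1)$ and $\dist(\Phi,z)=o(\eta)$ as $\eta\to0$.

On this neighborhood replace $\Phi$ by $\exp_z(\zeta\exp_z^{-1}\Phi)$. Here $\zeta$ is a cutoff function that is $0$ within distance $\eta$ of the component and $1$ near the edge of the neighborhood, with $|d\zeta|\le2/\eta$. For small $\eta$ the new map has $\|d\Phi\|<1$ there, and the degree is unchanged. So we may assume that $\dist(\supp d\Phi,\partial M)>l$.

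\emph{Step 2: cutting off the neck.}
Apply Theorem~\ref{thm:cut} with $K=\supp d\Phi$ and $q=\mathfrak a(d\Phi)$. By homogeneity, the new metric on $D$ satisfies $\scal>\mathfrak a(d\Phi)$. Near $\partial D$ the map $\Phi$ is locally constant, so by (S1) we may assume in addition that the metric is doubling. Replace $D$ by a component on which $\Phi$ has non-zero degree. Let $\partial_1D,\dots,\partial_mD$ be its boundary components, and let $z_i$ be the value of $\Phi$ on $\partial_iD$.

\emph{Step 3: closing up.}
Let $Q=\Z/2*\dots*\Z/2$, with generators $s_1,\dots,s_m$. This group is residually finite. Given $R\in\mathbb N$, choose a finite quotient $\overline Q$ into which the reduced words of length at most $R+1$ inject, and on which the parity of word length is defined. Put
\[
Y=(\overline Q\times D)/\!\sim,\qquad(\gamma,x)\sim(\gamma s_i,x)\ \text{ for }x\in\partial_iD .
\]
This is a closed connected manifold with a smooth metric. We orient the copies of $D$ according to parity.

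Fix $z_0\in S^n$. Let $\alpha_i\colon[0,R]\to S^n$ be a geodesic from $z_i$ to $z_0$ of speed at most $\pi/R$. Let $\beta_i\colon D\to[0,1]$ be smooth, equal to $0$ near $\partial_iD$ and to $1$ near the other boundary components. Define $\Psi$ as follows:
\begin{itemize}
\item $\Psi=\Phi$ on the copy indexed by the identity;
\item $\Psi=\alpha_{i_1}\circ(j-1+\beta_{i_j})$ on the copy indexed by a reduced word $s_{i_1}\cdots s_{i_j}$ with $1\le j\le R$;
\item $\Psi=z_0$ on all other copies.
\end{itemize}
These definitions are locally constant near the boundaries and agree across them. Off the first copy, $d\Psi$ has rank at most one and norm $O(1/R)$. Thus $\deg\Psi=\deg(\Phi|_D)\neq0$, and $\scal_Y>\mathfrak a(d\Psi)$ for large $R$.
\end{proof}

With the second choice of $\mathfrak a$, this is the reduction of Conjecture~\ref{conj:neck} announced in the introduction. For the first choice we use the following result.

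\begin{thm}[{\cite[Theorem 2.1]{WWXZ}}]\label{thm:wwxz}
Let $W$ be a compact oriented Riemannian manifold of dimension $n+1$, and let $F\colon\partial W\to S^n$ be smooth. If $\scal>0$ on $W$ and $H>\|dF\|_{\tr}$ on $\partial W$, then $\deg F=0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:neck}]
Suppose that $\deg\Phi\ne0$. Proposition~\ref{prop:closed} gives $Y$ and $\Psi$ with $\scal_Y>\frac{n-1}nT^2$, where $T=\|d\Psi\|_{\tr}$. We finish with a compact version of the half-cylinder argument in \cite[Section 2.2]{WWXZ}.

Let $W=Y\times[0,L]$ carry the product metric. Define $F=\Psi$ on $Y\times\{0\}$, and let $F$ be constant on $Y\times\{L\}$. Since $4/c_{n+1}=(n-1)/n$, every smooth $\varphi$ on $W$ satisfies
\begin{align*}
2\int_{Y\times\{0\}}T\varphi^2&=-2\int_WT\,\partial_t\Big(\big(1-\tfrac tL\big)\varphi^2\Big)\\
&\le\int_W\Big(c_{n+1}(\partial_t\varphi)^2+\Big(\frac{n-1}nT^2+\frac{2T}L\Big)\varphi^2\Big).
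\end{align*}
For large $L$ it follows that $\En_W(\varphi)>2\int_{\partial W}\|dF\|_{\tr}\,\varphi^2$ for all $0\ne\varphi\in H^1(W)$. Lemma~\ref{lem:conf}, in dimension $n+1$, gives a conformal psc metric on $W$ with $H>\|dF\|_{\tr}$. This contradicts Theorem~\ref{thm:wwxz}.
\end{proof}

\end{document}
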